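# Tate cohomology of cusp forms and multiplicities at Iwahori level

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a split semisimple group over a global function field whose characteristic is not too small for $G$. Let $\rho$ be a Langlands parameter with Zariski dense image and unipotent monodromy. We compute the dimension of the space of cusp forms of Iwahori level attached to $\rho$. It is a product of Euler characteristics of fixed loci in Springer fibres, as the multiplicity conjecture of Kottwitz and Arthur predicts. We start from multiplicity one for everywhere unramified parameters, and descend along three cyclic extensions of large prime degree by means of Tate cohomology.

## 1. Introduction

Let $F$ be the function field of a smooth, projective, geometrically connected curve $X$ over $\mathbb F_q$, of characteristic $p$. Let $G$ be a split semisimple group over $\mathbb F_q$. Let $\hat G$ be its dual group, and let $\mathcal B$ be the flag variety of $\hat G$. V. Lafforgue [Laf2] decomposed the cusp forms on $G(\mathbb A_F)$ according to parameters $\rho:\Gamma_F\to\hat G(\overline{\mathbb Q}_\ell)$. The size of each piece is the subject of the multiplicity conjecture of Kottwitz and Arthur ([Ko], [Ar]).

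Suppose that $\rho$ has Zariski dense image, is unramified outside a finite set $S$, and is unipotent on inertia at every $x\in S$. Let $s_x$ be the semisimple part of an arithmetic Frobenius at $x$, and let $N_x$ be the logarithm of the monodromy. Let $\mathcal B^{s_x,N_x}$ be the variety of Borel subgroups containing $s_x$ and $\exp N_x$. The conjecture gives a member $\otimes_v\pi(\tau_v)$ of the packet of $\rho$ the multiplicity $\prod_v\dim\tau_v$, where the $\tau_v$ are representations of the local component groups. By the Kazhdan–Lusztig classification [KL], the sum $\sum_\tau\dim\tau\cdot\dim\pi(\tau)^{I_x}$ is the Euler characteristic $\mathsf e(\mathcal B^{s_x,N_x})$. Here $I_x$ is an Iwahori subgroup. So the conjecture predicts the number of cusp forms of Iwahori level attached to $\rho$.

For general linear groups, this prediction follows from the work of L. Lafforgue [Laf1]. For general $G$, Böckle, Harris, Khare and Thorne [BHKT] proved potential automorphy of unramified parameters. Multiplicity one for unramified parameters now follows from the work of Gaitsgory and Raskin [GR], completed by [O1]. In the presence of unipotent monodromy, [O2] and [O3] construct Hecke eigensheaves over $\overline{\mathbb F}_q$, either for one point with regular monodromy or for $\mathrm{SL}_n$. We know of no earlier multiplicity formula for ramified parameters of a general group.

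We assume throughout that $p$ satisfies the conditions of [AGKRRV, §§14.4.1 and D.1.1], which exclude finitely many primes for each root datum. Our main result is the following.

**Theorem 1.0.1.** *Let $\rho:\Gamma_{F,S}\to\hat G(\overline{\mathbb Q}_{\ell_0})$, with $\ell_0\ne p$, be continuous with Zariski dense image, and unipotent on inertia at every $x\in S$. Let $I_S=\prod_{x\in S}I_x\times\prod_{v\notin S}G(\mathfrak o_v)$. Then the space $\mathcal A_\rho(I_S)$ of cusp forms of level $I_S$ with the Hecke eigenvalues of $\rho$ satisfies*
$$\dim\mathcal A_\rho(I_S)=\prod_{x\in S}\mathsf e(\mathcal B^{s_x,N_x}).$$

The theorem is proved in Section 6. It has no hypothesis on $q$, on the genus, or on the orbits of the $N_x$. The preprints [GR] and [O1], and the condition on $p$, enter only through Theorem 2.1.1 below. If $N_x$ is regular, then $\mathcal B^{s_x,N_x}$ is a point. This gives the following.

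**Corollary 1.0.2.** *If every $N_x$ is regular, then exactly one cuspidal representation attached to $\rho$ has an $I_S$-fixed vector, and it has multiplicity one.*

The main tool comes from Dhar and Nadimpalli [DN]. They control Jacquet modules of Tate cohomology by counting orbits of an automorphism of order $\ell$ on a compact unipotent group ([DN, Lemma 3.3.1]). They also compare Tate cohomology with traces on a lattice ([DN, Lemma 5.4.1], after Ronchetti). In Section 3 we apply the orbit count to constant terms, which are global Jacquet functors. It shows that mod-$\ell$ cusp forms vanish at bundles with an automorphism of order $\ell$. This lets us compute the Tate cohomology of cusp forms exactly. The ramified case reads as follows; the terms are defined in Sections 2 and 3.

**Theorem 1.0.3.** *Let $\ell$ be large, let $\mu_\ell\subset F$, and let $E/F$ be cyclic of degree $\ell$, ramified exactly at $S$. Suppose that $\bar\rho$ remains big over $E$. Then the Tate cohomology of the everywhere unramified mod-$\ell$ cusp forms over $E$, localised at $\bar\rho$, is the Frobenius twist of*
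$$\bigoplus_{\nu\in(X_*/\ell)^S/W^S}M_F(K_\nu)/\lambda .$$
*Here $K_\nu$ is parahoric at $S$, and is of Iwahori type when $\nu$ is regular.*

As $\ell$ grows, almost all $\nu$ are regular. So the unramified theorem over $E$ counts forms of Iwahori level over $F$, with a relative error $O(1/\ell)$. In Sections 4 and 5, patching turns this estimate into an exact formula, because the quantity estimated is an integer. The existence of $E$ requires an extension of the constant field, which two more Tate cohomology arguments remove.

Smith theory for automorphic forms is due to Treumann and Venkatesh [TV]. It was combined with automorphy lifting in [BFHKT] to obtain base change, whereas we use it for descent. The comparison of two inertial types is Taylor's Ihara avoidance [Ta], in the language of cycles of [EG] and [Sh]. The cycle used in Section 4 is modelled on the coherent Springer sheaf of [BCHN].

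### Notations

1. We write $\Gamma_{F,S}$ for the Galois group of the maximal extension unramified outside $S$. We use $\mathfrak o_v,\varpi_v,k_v,q_v$ in the usual way. We put $F_j=F\mathbb F_{q^j}$ and $\overline X^\circ=(X\setminus S)_{\overline{\mathbb F}_q}$.
2. Let $T$ be a split maximal torus of $G$, of rank $r$, with cocharacter lattice $X_*$ and Weyl group $W$. We fix $q^{1/2}\in\overline{\mathbb Q}$, and an embedding $\overline{\mathbb Q}\subset\overline{\mathbb Q}_\ell$ for each $\ell$.
3. A prime $\ell\neq p$ is *large* if it exceeds a bound depending only on the root datum and on $|S|$. In particular $\ell\nmid|W|\,|Z(\hat G)|$. We denote by $\mathcal O$ the integers of a sufficiently big finite extension of $\mathbb Q_\ell$, with uniformiser $\lambda$ and residue field $k$.
4. For a compact open subgroup $K$, put $\mathrm{Bun}(K)=G(F)\backslash G(\mathbb A_F)/K$. Let $C_c(K,A)$ be the finitely supported $A$-valued functions on it. The space $\mathcal A_\rho(K)$ consists of the cusp forms whose Hecke eigenvalues are given by $\rho$ at almost all places.

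## 2. Parameters with big image

In this section we list the results that we quote, and we collect some consequences of a large residual image.

### 2.1. Quoted results

**Theorem 2.1.1** ([GR, §0.2], [O1]). *Over any function field of characteristic $p$, an everywhere unramified parameter with Zariski dense image is attached to exactly one line of unramified cusp forms.*

Indeed, these papers identify the finitely supported unramified functions with the sections of the dualising sheaf of the stack of arithmetic local systems, compatibly with Hecke operators. A Zariski dense parameter is an open and closed point of this stack. It contributes one line, which is cuspidal. No other parameter has the same Frobenius classes ([BHKT, §6]).

We also use the following facts.

**(F1)** A cuspidal representation $\pi$ has a semisimple parameter, which is unramified where $\pi$ is and matches its Satake parameters [Laf2]. If $\pi_v$ is a subquotient of the principal series of a character $\xi$, then the semisimplified local parameter is that of $\xi$ [GL].

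**(F2)** If $\rho'$ has Zariski dense image, then $\operatorname{Ad}\rho'$ is pure of weight $0$ [Laf1]. Hence, by [De2], geometric Frobenius has weights at least $1$ on $H^1(\overline X^\circ,\operatorname{Ad}\rho')$. If the monodromy at $x$ is unipotent, then $N_x$ lies in the open orbit of the centraliser of $s_x$ on the $q_x$-eigenspace of $s_x$.

**(F3)** The Frobenius classes of $\rho$ are algebraic. For each $\ell\ne p$ there is a Zariski dense $\rho_\ell:\Gamma_{F,S}\to\hat G(\overline{\mathbb Q}_\ell)$ with the same classes ([Dr], [BHKT, §6]). For an irreducible representation $V$ of $\hat G$, the reduction of $V\circ\rho_\ell$ is absolutely irreducible for almost all $\ell$ [BGP]. The semisimplified local representations are independent of $\ell$ ([De1, Théorème 9.8]).

**(F4)** For $\ell>2$, a continuous representation of $\Gamma_{F,S}$ over $k((t))$ has finite geometric monodromy. This is de Jong's conjecture, proved in [Ga].

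**(F5)** The unramified principal series of $t\in\hat T$ is irreducible if $t$ has trivial stabiliser in $W$ and no root takes the value $q_v$ on $t$ [Ka].

By (F2) and (F3), every $\rho_\ell$ has unipotent monodromy, and both sides of Theorem 1.0.1 are unchanged when $\rho$ is replaced by $\rho_\ell$. The Frobenius eigenvalues on $H^1(\overline X^\circ,\operatorname{Ad}\rho_\ell)$ are determined by the $L$-function, so they are independent of $\ell$.

### 2.2.

Fix an embedding of $\hat G$ in a special linear group. A subset of $\hat G(\bar k)$ is *$D$-dense* if no non-zero function of degree at most $D$ vanishes on it. Fix $D$ large in terms of $\hat G$. We call $\bar\rho$ *big* if the commutator subgroup of its image is $D$-dense.

**Lemma 2.2.1.** *For almost all $\ell$, the reduction $\bar\rho_\ell$ is big over every metabelian Galois extension of $F$.*

*Proof.* Fix $D'$. The functions of degree at most $D'$ lie in the span of the matrix coefficients of finitely many irreducible representations. For almost all $\ell$, their composites with $\bar\rho_\ell$ are absolutely irreducible by (F3). They are pairwise non-isomorphic, since their traces differ at some Frobenius element. By Burnside's theorem, the image of $\bar\rho_\ell$ is $D'$-dense.

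The threefold iterated commutator $\hat G^8\to\hat G$ is dominant. Pulling functions back along it, we see that the third derived subgroup of the image is $D$-dense once $D'$ is large. ∎

**Lemma 2.2.2.** *Let $\ell$ be large, and let $\bar\rho:\Gamma\to\hat G(k)$ be a big representation of a profinite group. Let $\Gamma_0$ be a closed subgroup containing the commutators.*

1. *For $0\ne\phi\in H^1(\Gamma,\hat{\mathfrak g}_k)$ there is $\tau\in\Gamma_0$ such that $\bar\rho(\tau)$ is strongly regular semisimple and $\phi(\tau)\notin(\tau-1)\hat{\mathfrak g}_k$.*
2. *If $\bar\rho'(\tau)$ and $\bar\rho(\tau)$ have conjugate semisimple parts for all $\tau$, then $\bar\rho'$ is conjugate to $\bar\rho$.*
3. *Every lift of $\bar\rho$ to $\overline{\mathbb Z}_\ell$ has Zariski dense image.*

*Proof.* Equations of degree at most $D$ which hold on a $D$-dense set hold on $\hat G$. Hence the $\Gamma_0$-submodules of $\hat{\mathfrak g}_{\bar k}$ are the sums of simple ideals. Likewise $\bar\rho(\Gamma_0)$ is centralised only by the centre, and it contains a strongly regular element $\bar\rho(\tau)$.

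(1) The restriction of $\phi$ to $\Gamma_0$ is non-zero, because $\Gamma_0$ has no invariants. The group $\bar\rho(\Gamma_0)$ has no non-trivial normal $\ell$-subgroup, so its $H^1$ in $\hat{\mathfrak g}_k$ vanishes for large $\ell$ [Gu]. Therefore $\phi(\Gamma_0\cap\ker\bar\rho)$ spans a non-zero ideal. No such ideal lies in $(\tau-1)\hat{\mathfrak g}_k$. If necessary, we multiply $\tau$ by an element of $\Gamma_0\cap\ker\bar\rho$.

(2) Since $\bar\rho$ is irreducible, we may replace $\bar\rho'$ by its semisimplification. Then $\operatorname{Ad}\bar\rho'$ is semisimple [Se2], so it equals $A(\operatorname{Ad}\bar\rho)A^{-1}$ for some linear map $A$. By density, $A$ normalises $\operatorname{Ad}\hat G$. The resulting automorphism fixes the invariant functions, again by density, so it is inner.

We may now assume that $\bar\rho'=\eta\bar\rho$ with $\eta$ a central character. Multiplication by $\eta(\tau)$ preserves the invariant functions on the $D$-dense set $\bar\rho(\tau[\Gamma,\Gamma])$. Hence $\eta(\tau)=1$.

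(3) The Lie algebra of the Zariski closure is a sum of simple ideals. If an ideal is missing, the image in that simple factor is finite. By Jordan's theorem it then satisfies an identity $[g^J,h^J]=1$ with $J$ bounded. This contradicts density. ∎

### 2.3.

Let $\bar\rho:\Gamma_{F,S}\to\hat G(k)$ be big, and let $R$ be its universal deformation ring ([BHKT, §5]).

**Lemma 2.3.1.** *The ring $R$ is generated by the values of invariant functions at Frobenius elements. It is finite over $\mathcal O$, and $R[1/\ell]$ is étale.*

*Proof.* By Lemma 2.2.2(1), a non-zero tangent vector moves the invariants of some element. With the Chebotarev theorem, this shows that these values generate $R$ topologically.

Consider a map $R\to k'[[t]]$. The corresponding representation has finite geometric image by (F4). This image has finite centraliser, so the whole image is finite and all invariants are constant. Thus $R/\lambda$ is Artinian.

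Finally, the tangent space at a lift $\rho'$ is the space of Frobenius invariants in $H^1(\overline X^\circ,\operatorname{Ad}\rho')$. It vanishes by Lemma 2.2.2(3) and (F2). ∎

## 3. Constant terms and Tate cohomology of cusp forms

In this section $\ell$ is large and $\bar\rho:\Gamma_{F,S}\to\hat G(k)$ is big. We split off the cusp forms attached to $\bar\rho$ from the finitely supported functions, and then compute their Tate cohomology.

### 3.1.

Let $K=\prod K_v$, with $K_v=G(\mathfrak o_v)$ for $v\notin S$. Let $\mathbb T$ be the tensor product of the spherical Hecke algebras at a set $\Sigma$ of places outside $S$. We allow $\Sigma$ to consist of almost all places. If our field is either term of a cyclic extension of degree $\ell$ over which $\bar\rho$ remains big, we also allow $\Sigma$ to consist of almost all places that are split in that extension.

Let $\mathfrak m\subset\mathbb T$ be the maximal ideal of $\bar\rho$. The $\mathcal O$-valued cusp forms of level $K$ form a lattice of finite rank in $C_c(K,\mathcal O)$. We denote its localisation at $\mathfrak m$ by $M(K)$, or by $M_F(K)$.

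**Lemma 3.1.1.**

1. *We have $M(K)\otimes\overline{\mathbb Q}_\ell=\bigoplus_{\rho'}\mathcal A_{\rho'}(K)$, where $\rho'$ runs over the deformations of $\bar\rho$. In particular $M(K)$ is independent of $\Sigma$, and it is an $R$-module.*
2. *Some $\epsilon\in\mathbb T$ acts on $C_c(K,\mathcal O)$ as a projector onto $M(K)$.*

*Proof.* (1) Let $\pi$ contribute to $M(K)$. By (F1) and Lemma 2.2.2(2), its parameter reduces to $\bar\rho$, at least over the cyclic extension used to define $\Sigma$. Over $F$ the two could only differ by a central character of order $\ell$, and there is none. By Lemma 2.3.1, the Hecke eigenvalues separate the deformations, and $R$ acts through Hecke operators.

(2) The idea of killing constant terms by a Hecke operator is borrowed from [LV]. Let $P=LU$ be a maximal standard parabolic subgroup, and let $\omega\neq0$ be a central cocharacter of $L$. There is a compact open group of ideles $J$ such that all constant terms along $P$ are invariant under $\omega(F^\times J)$.

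Choose $g$ in the commutator subgroup of the image of $\bar\rho$ such that $z(g)\neq1$ for all $z\in W\omega$. Here we conjugate the semisimple part of $g$ into $\hat T$. The Chebotarev theorem, applied in one large degree, gives $v,w\in\Sigma$ with
$$\deg v=\deg w,\qquad \varpi_v/\varpi_w\in F^\times J,\qquad \bar\rho(\mathrm{Fr}_v)=1,\qquad \bar\rho(\mathrm{Fr}_w)\sim g .$$
Through the Satake isomorphisms at $v$ and $w$, define
$$t_P=\prod_{z,z'\in W\omega}(z_v-z'_w)\in\mathbb T .$$
Then $t_P\notin\mathfrak m$. In the Hecke algebra of $L$, the element $t_P$ is divisible by $\omega_v-\omega_w$. This difference kills the constant terms along $P$. Hence $t=\prod_Pt_P$ maps $C_c(K,\mathcal O)$ into the cusp forms.

Choose $t'$ such that $tt'$ acts on the cusp forms as the projector onto $M(K)$, and put $\epsilon=(tt')^2$. ∎

Thus $M(K)$ is a canonical direct summand of $C_c(K,\mathcal O)$. Its reduction $\overline M(K)=M(K)/\lambda$ is the generalised eigenspace for $\mathfrak m$ in $C_c(K,k)$.

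### 3.2. Constant terms

The next lemma is the orbit count in the proof of [DN, Lemma 3.3.1]. Haar measures on compact groups have volume one.

**Lemma 3.2.1.** *Let $\mathcal U$ be a pro-$p$ group with an automorphism $\tau$ of order dividing $\ell$. If $f:\mathcal U\to k$ is locally constant and $\tau$-invariant, then $\int_{\mathcal U}f=\int_{\mathcal U^\tau}f$.*

*Proof.* Since $\ell\neq p$, fixed points commute with passage to a finite $\tau$-stable quotient. So we may assume that $\mathcal U$ is finite. The free orbits contribute zero in $k$, both to $\sum f$ and to $|\mathcal U|$. ∎

**Lemma 3.2.2.** *Let $\kappa\supset\mathbb F_q$ be a field containing a primitive $\ell$-th root of unity $\zeta$. If $\gamma\in G(\kappa)$ and $\gamma^\ell=1$, then $\gamma=\nu(\zeta)$ for a cocharacter $\nu$ over $\kappa$ whose centraliser is $Z_G(\gamma)^\circ$.*

*Proof.* Take a maximal $\kappa$-torus containing $\gamma$, and a geometric cocharacter $\nu_0$ of it with $\nu_0(\zeta)=\gamma$. Let $W'$ be the stabiliser of $\gamma$ in the Weyl group. It contains the image of the Galois group, and the reflections in the roots that are trivial on $\gamma$. Take $\nu=c\sum_{w\in W'}w\nu_0$, where $c|W'|\equiv1\bmod\ell$. ∎

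Call a point $g\in\mathrm{Bun}(K)$ *bad* if $\ell$ divides the order of the finite group $G(F)\cap gKg^{-1}$.

**Proposition 3.2.3.** *If $\mu_\ell\subset F$, then every $k$-valued cusp form $f$ vanishes at the bad points.*

*Proof.* Let $\gamma\in G(F)\cap gKg^{-1}$ have order $\ell$, and write $\gamma=\nu(\zeta)$ as in Lemma 3.2.2. The parabolic subgroup of $\nu$ is proper, and $\gamma$ has no non-trivial fixed point on its unipotent radical $U$.

Choose a $\gamma$-stable compact open subgroup $\mathcal U\subset U(\mathbb A_F)$ which surjects onto $U(F)\backslash U(\mathbb A_F)$. It is a pro-$p$ group. The function $u\mapsto f(ug)$ is invariant under conjugation by $\gamma$. By cuspidality and Lemma 3.2.1,
$$0=\int_{\mathcal U}f(ug)\,du=f(g).\qquad∎$$

As a first application, we recover a freeness statement of the kind proved in [BHKT, §8].

**Corollary 3.2.4.** *Assume that $\mu_\ell\subset F$. If $K_1$ is normal in $K_0$ and $\Delta=K_0/K_1$ is an $\ell$-group, then $M(K_1)$ is free over $\mathcal O[\Delta]$.*

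*Proof.* The group $\widehat H^0(\Delta,C_c(K_1,k))$ is the space of functions on the set of non-free orbits. These orbits are bad points of $\mathrm{Bun}(K_0)$. So the direct summand $\widehat H^0(\Delta,\overline M(K_1))$ vanishes by Proposition 3.2.3. It follows that $\overline M(K_1)$ is free over $k[\Delta]$ ([Se1, Chapter IX]), and the corollary follows. ∎

### 3.3. Tate cohomology

Let $E/F$ be cyclic of degree $\ell$ with generator $\sigma$, and assume that $\bar\rho$ remains big over $E$. We consider two cases, with a level $K\subset G(\mathbb A_E)$ in each.

- **(a)** $E=F_\ell$, the level $K$ is the Iwahori level at $S$, and $\ell\nmid q_x-1$ for some $x\in S$.
- **(b)** $\mu_\ell\subset F$, the extension is ramified exactly at $S$, and $K=\prod_wG(\mathfrak o_w)$.

In both cases every class $\nu\in H^1(\sigma,K)$ has the form $g_\nu^{-1}\sigma(g_\nu)$, as we now check. We put $K_\nu=G(\mathbb A_F)\cap g_\nu Kg_\nu^{-1}$.

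In case (a), Lang's theorem shows that there is only one class, and $K_\nu=I_S$. There are no bad points, since $\ell$ does not divide the pro-order of the Iwahori subgroup above $x$.

In case (b), only the places $x\in S$ contribute. The kernel of reduction is pro-$p$, so the classes at $x$ are the conjugacy classes of elements of $G(k_x)$ of order dividing $\ell$. By Lemma 3.2.2,
$$H^1(\sigma,K)=(X_*/\ell)^S/W^S .$$
We take $g_\nu=\nu(\varpi)$ at $x$, where $\varpi$ is a uniformiser of $E_x$ with $\sigma\varpi=\zeta\varpi$. The Kottwitz invariant over $E_x$ is $\ell$ times that over $F_x$, and $\ell\nmid|\pi_1(G)|$. So $K_{\nu,x}$ is the parahoric subgroup of the point $\pm\nu_x/\ell$ of the apartment. It is an Iwahori subgroup when $\nu_x$ is *regular*, that is, when no root vanishes on $\nu_x$ modulo $\ell$.

**Theorem 3.3.1.** *In cases (a) and (b), restriction of functions gives an isomorphism*
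$$\widehat H^0(\sigma,\overline M_E(K))\simeq\bigoplus_\nu\{f^\ell:f\in\overline M_F(K_\nu)\}.$$
*Moreover $M_E(K)\simeq\mathcal O^a\oplus\mathcal O[\sigma]^b$, with $a=\operatorname{tr}(\sigma\mid M_E(K))=\sum_\nu\operatorname{rk}M_F(K_\nu)$.*

*Proof.* Consider the map
$$\iota:\bigsqcup_\nu\mathrm{Bun}_F(K_\nu)\to\mathrm{Bun}_E(K)^\sigma,\qquad h\mapsto hg_\nu .$$
Let $g$ be a fixed point, and put $A=G(E)\cap gKg^{-1}$. The stabiliser of $gK$ in $G(E)\rtimes\langle\sigma\rangle$ is an extension of $\langle\sigma\rangle$ by $A$. A splitting of this extension gives a cocycle in $K$ and a cocycle in $G(E)$, which agree in $H^1(\sigma,G(\mathbb A_E))$. The first is trivial there. So the second is trivial, by the Hasse principle for split groups ([Laf2, §12]).

It follows that $\iota^{-1}(g)$ is the set of $A$-conjugacy classes of splittings. In particular it is finite, and it is a single point when $g$ is not bad. The stabiliser of a point $h$ over $g$ is $A^\sigma$, and $|A^\sigma|\equiv|A|\bmod\ell$. So $\iota$ is a bijection between the points that are not bad on the two sides.

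The group $\widehat H^0(\sigma,C_c(K,k))$ is the space of finitely supported functions on the fixed points, and $\widehat H^0(\sigma,\overline M_E(K))$ is a direct summand of it. By Proposition 3.2.3, $\iota^*$ is injective on this summand.

We now use Hecke operators at the places split in $E/F$. For $t\in\mathbb T_E/\lambda$, put $\mathrm N(t)=\prod_i\sigma^it$, and let $\beta(t)$ be the restriction of $\mathrm N(t)$ to $G(\mathbb A_F)$. By [TV, §4], $\beta$ is a Frobenius-semilinear ring homomorphism, and
$$\iota^*(\mathrm N(t)f)=\beta(t)\,\iota^*f$$
for every invariant function $f$. The map $\beta$ sends a double coset at a split place to the same double coset at the place below. So it is surjective, and $\mathfrak m'=\beta(\mathfrak m_E)$ is the Frobenius twist of $\mathfrak m_F$. The generalised eigenspace $M'$ of $\mathfrak m'$ is the right-hand side of the theorem. The displayed formula shows that $\iota^*$ maps our summand into $M'$.

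Conversely, let $f\in M'$. It vanishes at the bad points, so $f=\iota^*\tilde f$ for some invariant $\tilde f\in C_c(K,k)$. With $\epsilon$ as in Lemma 3.1.1, we have $\mathrm N(\epsilon)\tilde f\in\overline M_E(K)$, and its restriction is $\beta(\epsilon)f$. Since $\beta(\epsilon)$ is invertible on $M'$, this proves surjectivity.

Finally, $M_E(K)$ is a direct summand of finite rank of a permutation module. By the Krull–Schmidt theorem it has the form $\mathcal O^a\oplus\mathcal O[\sigma]^b$. Both the trace of $\sigma$ and the dimension of the Tate cohomology are equal to $a$. ∎

**Corollary 3.3.2.** *In case (a), let $\rho$ lift $\bar\rho$. Assume that $H^1(\Gamma_{F,S},\hat{\mathfrak g}_k)$ and $H^1(\Gamma_{E,S},\hat{\mathfrak g}_k)$ vanish. If $\dim\mathcal A_{\rho|\Gamma_E}(K)<\ell$, then this dimension equals $\dim\mathcal A_\rho(I_S)$.*

*Proof.* Over each of the two fields, $\rho$ is the only deformation. So the two dimensions are $a+\ell b$ and $a$. ∎

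**Corollary 3.3.3.** *In case (b), the sum $\sum_\nu\operatorname{rk}M_F(K_\nu)$ is the number of deformations of $\bar\rho$ to $\overline{\mathbb Z}_\ell$ which become everywhere unramified over $E$.*

*Proof.* By Lemma 2.2.2(3) and Theorem 2.1.1, the space $M_E(K)\otimes\overline{\mathbb Q}_\ell$ is a sum of lines, one for each unramified deformation $\rho'$ over $E$. These lines are permuted by $\sigma$.

If $\rho'$ is $\sigma$-stable, then for each $\tau\in\Gamma_F$ there is a unique lift of $\bar\rho(\tau)$ which conjugates $\rho'$ to $\rho'^\tau$. So the stable $\rho'$ correspond bijectively to the deformations in the statement.

It remains to see that $\sigma$ acts trivially on a stable line. Use complex coefficients, and let $\sigma f=\xi f$. Let $c$ be a Chevalley involution of $G$ over $\mathbb F_q$. Composition with $c$ and complex conjugation each replace the eigenvalue of a real Hecke operator by the eigenvalue of its adjoint. Hence $\overline{f\circ c}$ is a multiple of $f$. But $\sigma$ acts on it by $\bar\xi$. Since $\ell$ is odd, $\xi=1$. ∎

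## 4. Cycles on local deformation spaces

This section is local. We assume that $\ell$ is large and that $q_x\equiv1\bmod\ell$ for all $x\in S$. We treat all places of $S$ together, writing $\mathbf G=\hat G^S$, $\mathbf T=\hat T^S$, $\mathbf W=W^S$ and $\mathbf q=(q_x)$. The statements may be checked after extending $\mathcal O$, so in the proofs we take $k$ algebraically closed.

### 4.1.

For $H=\prod H_x\subset\mathbf G$ reductive, let
$$\mathcal X_H=\{(\Phi,\gamma)\in H^2:\Phi\gamma\Phi^{-1}=\gamma^{\mathbf q}\}.$$
This scheme is reduced, and is flat over $\mathcal O$ of pure relative dimension $\dim H$ [DHKM].

Suppose that the local restrictions of $\bar\rho$ are tame and are given by a pair $(\bar\Phi,\bar\gamma)$, with $\bar\Phi\in\mathbf T(k)$ and $\bar\gamma$ unipotent. Their framed deformation ring $R^{\rm loc}$ is the completed local ring of $\mathcal X_{\mathbf G}$ at this pair. We assume that there is a lift with $\gamma$ unipotent. Let $s$ be the Teichmüller lift of $\bar\Phi$, and put $H=Z_{\mathbf G}(s)^\circ$ and $d=\dim H$. There are only finitely many possibilities for $H$.

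In any lift to an Artinian ring, the prime-to-$\ell$ part of $\Phi$ is conjugate to $s$. It is a power $\Phi^j$ with $j$ highly divisible by $\ell$, so it commutes with $\gamma$. Hence $R^{\rm loc}$ is a power series ring over the completed local ring $R_H$ of $\mathcal X=\mathcal X_H$ at $(1,\bar\gamma)$. We identify the irreducible components, and the cycles, of these two rings.

Projection along a trace form gives an equivariant map $\mathrm{lg}:H\to\mathfrak h$ with $\mathrm{lg}(1)=0$, which is étale at $1$. By equivariance it is étale at every unipotent element. For $\Phi$ in the formal neighbourhood of $1$, and $Y=\mathrm{lg}\,\Phi$, we have
$$\Phi\gamma=\gamma\Phi\iff\operatorname{Ad}(\gamma)Y=Y.\tag{4.1}$$
The point of (4.1) is that the second condition is linear in $Y$.

### 4.2. The Springer cycle

Let $\chi\in\mathbf T[\ell]$. A component of $\mathcal X$ has *type* $\chi$ if, in characteristic zero, the semisimple part of $\gamma$ on it is $H$-conjugate to $\chi$. For such a component $B$, take a general point $(\Phi,\gamma)$. Let $\mathcal F$ be the scheme of Borel subgroups of $H$ which contain $\Phi$ and $\gamma$ and project $\gamma$ to $\chi$. Put
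$$a_B=\mathsf e(\mathcal F),\qquad Z(\chi)=\sum_Ba_B[B].$$
A bar denotes the reduction of a cycle modulo $\lambda$.

**Proposition 4.2.1.** *Each $a_B$ is at least $1$, and the cycle $\overline{Z(\chi)}$ is independent of $\chi$.*

*Proof.* We first study $\mathcal F$. Write $\gamma=\chi\exp N$, and let $\phi$ be a Jacobson–Morozov cocharacter for $N$ in $Z_H(\chi)$. Then $\Phi$ runs over the coset $\phi(\mathbf q^{1/2})Z_H(\gamma)$.

Write $Z_H(\gamma)=L\ltimes U$, with $L$ centralising $\phi$. For $z\in L$ of finite order, $\phi(\mathbf q^{1/2})z$ has no fixed vector in $\operatorname{Lie}U$. The same holds for general $z$, which is also semisimple. All elements of $\phi(\mathbf q^{1/2})zU$ are then conjugate. So $\Phi$ is semisimple at a general point of $B$.

Let $V=\{N'\in\mathfrak h^\chi:\operatorname{Ad}(\Phi)N'=\mathbf qN'\}$. A general point of $B$ lies on no other component, so $V\subset[\mathfrak h^\chi,N]$. Taking eigenspaces of $\Phi$, we see that $N$ lies in the open orbit of $Z_H(\Phi,\chi)^\circ$ on $V$.

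The pairs consisting of a Borel subgroup, fixed by $\Phi$ and $\chi$, and an element of $V$ in its nilradical form a smooth variety. The scheme $\mathcal F$ is open and closed in its fibre over $N$, so $\mathcal F$ is smooth. It is the fixed locus of $\Phi$ on a Springer fibre of the connected group $Z_H(\chi)$. Thus it is non-empty and has no odd cohomology ([KL, Theorem 4.1]). This gives $a_B\ge1$.

Now let $\mathcal P_\chi$ be the scheme of triples $(\mathfrak B,\Phi,\gamma)$, where $\mathfrak B$ is a Borel subgroup of $H$ containing $\Phi$ and $\gamma$, and $\gamma$ projects to $\chi$. Let $\mathfrak b\supset\mathfrak u$ be the tautological bundles. The scheme $\mathcal P_\chi$ is smooth over $\mathcal O$ of relative dimension $d+\operatorname{rk}\mathfrak u$.

Since $\chi^{\mathbf q}=\chi$, the expression $\log(\Phi\gamma\Phi^{-1}\gamma^{-\mathbf q})$ is a section of $\mathfrak u$. Its zero scheme $\mathcal Z$ is proper over $\mathcal X$. Push the localised top Chern class forward to $\mathcal X$. The result has the top dimension, so it is a well-defined cycle. This construction commutes with specialisation ([Fu, §§14.1, 20.3]), and modulo $\lambda$ all the data are independent of $\chi$.

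It remains to identify this cycle with $Z(\chi)$. Over a dense open subset of $B$, the map $\mathcal Z\to B$ is smooth with fibre $\mathcal F$. There the localised class is the top Chern class of the excess bundle. On $\mathcal F$, the class of that bundle in $K$-theory is
$$[\mathfrak u]-\big([\mathfrak h/\mathfrak b]+[\mathfrak b]+[\mathfrak u]\big)+\big([T\mathcal F]+d\big)=[T\mathcal F].$$
So the coefficient of $B$ is $\mathsf e(\mathcal F)$. ∎

We keep the notation $Z(\chi)$ for the pull-back to $R^{\rm loc}$, and we write $\mathsf Z\neq0$ for the common reduction.

**Lemma 4.2.2.** *Suppose that a lift with $\gamma$ unipotent lies on a unique component $B$ of $R^{\rm loc}$. Then its invariants $(s_x,N_x)$ satisfy*
$$[\mathbf W:W_H]\,a_B=\prod_{x\in S}\mathsf e(\mathcal B^{s_x,N_x}).$$

*Proof.* Write the lift as $(s\Phi_1,\exp N)$, and let $\Phi'$ be the semisimple part of $\Phi_1$. The points of $\mathcal X$ with monodromy conjugate to $N$ form a smooth variety of dimension $d$. So $B$ comes from its connected component through our point.

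By the Lefschetz formula, the Euler characteristic of the fixed locus of $\Phi'$ on the Springer fibre of $N$ in $H$ is the trace of $\Phi_1$ on the cohomology of that fibre. This trace is constant in connected families, so it equals $a_B$.

The element $s$ is an $\ell$-adic limit of powers of $s\Phi'$. Its fixed locus in $\mathcal B^S$ consists of $[\mathbf W:W_H]$ copies of the flag variety of $H$. The formula follows. ∎

### 4.3.

Call $\chi$ *regular* if no root of $\mathbf G$ is trivial on it. We use the following remark twice. Let $A_0$ be a complete local domain, and let $\bigoplus_jA_j$ be a finitely generated graded domain over it. Then the completion $\prod_jA_j$ is a domain.

**Lemma 4.3.1.** *If $\chi$ is regular, then $Z(\chi)$ is a single irreducible component of $R^{\rm loc}$, with coefficient one.*

*Proof.* The scheme $\mathcal F$ is a point. Let $A_0$ be the completed local ring at $\bar\gamma$ of the fibre of $H\to\mathbf T/W_H$ over $\chi$. Using $\mathrm{lg}$, we see that $A_0$ is flat over $\mathcal O$, and that $A_0/\lambda$ is a completed local ring of the nilpotent cone. This cone is normal, so $A_0$ is a domain.

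On a component of type $\chi$ we have $\gamma^\ell=1$. So the relation defining $\mathcal X$ becomes (4.1). Over $A_0[1/\ell]$, the solutions $Y$ form a vector bundle. Its closure over $A_0$ is the spectrum of a graded domain, and the remark applies. ∎

**Lemma 4.3.2.** *The reductions of the components of $R^{\rm loc}$ of type $1$ are linearly independent.*

*Proof.* By the logarithm, these are the branches at $(1,\log\bar\gamma)$ of
$$\mathcal V=\{(\Phi,N):N\text{ nilpotent},\ \operatorname{Ad}(\Phi)N=\mathbf qN\}.$$
For large $\ell$, the locus where $N$ lies in a given nilpotent orbit is smooth over $\mathcal O$ of relative dimension $d$. Write $o(\cdot)$ for the orbit of $N$ at a generic point. A branch $C$ of the special fibre lies on exactly one branch $B$ with $o(B)=o(C)$. Every other branch through $C$ has a larger orbit.

It is therefore enough to show that every $B$ contains some $C$ with $o(C)=o(B)$. For then, in a linear relation, a term with $o(B)$ maximal cannot cancel.

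Branches correspond to points of the normalisation. Let $\tilde B$ be the normalisation of a component of $\mathcal V$, with orbit $o$. We must prove the following claim: *every closed point $z\in\tilde B_k$ with $\Phi=1$ lies in the closure of the locus $N\in o$ of $\tilde B_k$.* We use descending induction on the orbit $o_0$ of $N_0=N(z)$, and we may assume that $o_0\neq o$.

We first show that some component $C$ of $\tilde B_k$ through $z$ has $o(C)\neq o_0$. Suppose not. Lift $N_0$ to an $\mathfrak{sl}_2$-triple over $\mathcal O$, with cocharacter $\phi$. Let $A$ be the completed local ring at $z$ of the inverse image in $\tilde B$ of the Slodowy slice. The action
$$t\cdot(\Phi,N)=\big(\phi(t)^{-1}\Phi\phi(t),\ t^2\operatorname{Ad}\phi(t)^{-1}N\big)$$
lifts to $\tilde B$, preserves the slice and fixes $z$. The coordinates of the slice have positive weights. The coordinates $y$ of $\mathrm{lg}\,\Phi$ along the centraliser of $N_0$ have weights at most $0$.

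By our supposition, $N=N_0$ set-theoretically on $\operatorname{Spec}A/\lambda$. Hence $A$ is finite over $\mathcal O[[y]]$. The weights occurring in $A/\mathfrak m_A^i$ are then bounded above, independently of $i$. So the coordinates of the slice are nilpotent in $A$. Since the slice is transversal, this gives $o=o_0$, a contradiction.

Take such a component $C$. By (4.1), the completion of $\mathcal V_k$ at $(1,N_0)$ is the completion of a cone in the variable $Y$. By the remark, its branches are completions of cones. Each of them therefore contains a point with $\Phi=1$ whose orbit is the generic one of the branch.

A branch of $C$ at $z$ maps onto one of these branches. So $z$ lies in the closure of the locus $\Phi=1$, $N\in o(C)$ of $C$. The closed points of this locus satisfy the claim by induction, and hence so does $z$. ∎

## 5. The multiplicity formula when $q\equiv1\bmod\ell$

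In this section we combine Corollary 3.3.3 with patching. We assume that $\ell$ is large and that $\rho=\rho_\ell$ satisfies the following conditions.

- We have $q\equiv1\bmod\ell$, and there is a cyclic extension $E/F$ of degree $\ell$ ramified exactly at $S\ne\emptyset$.
- The reduction $\bar\rho$ is big over $E$.
- At each $x\in S$, some Frobenius element has semisimple image under $\bar\rho$.

So Section 4 applies.

### 5.1. Patching

Let $\Delta=\prod_{x\in S}T(k_x)/\ell$, and let $K_1$ be the kernel of $I_S\to\Delta$. Class field theory identifies the characters of $\Delta$ with $\mathbf T[\ell]$.

**Proposition 5.1.1.** *There are a power series ring $R_\infty$ over $R^{\rm loc}$, a power series ring $S_\infty$ over $\mathcal O$ of the same dimension, a local map $S_\infty\to R_\infty$, and an $R_\infty[\Delta]$-module $M_\infty$ with the following properties. Let $\mathfrak a$ be the augmentation ideal of $S_\infty$.*

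1. *We have $R_\infty/\mathfrak a\simeq R$, compatibly with restriction to the places of $S$.*
2. *The module $M_\infty$ is finite free over $S_\infty[\Delta]$, and $(M_\infty/\mathfrak a)[1/\ell]\simeq M(K_1)[1/\ell]$ over $R[\Delta]$.*
3. *On $M_\infty(\chi)=M_\infty\otimes_{\mathcal O[\Delta],\chi}\mathcal O$, the $\mathbf G$-invariant functions of $\gamma$ act by their values at $\chi$.*

*Proof.* This is the Taylor–Wiles method, as in [BHKT] and [Ta]. We verify its inputs.

We have $\hat{\mathfrak g}_k^*(1)\simeq\hat{\mathfrak g}_k$. Let $h=\dim H^1(\Gamma_{F,S},\hat{\mathfrak g}_k)$. Apply Lemma 2.2.2(1) with $\Gamma_0$ the geometric subgroup. For each $i\ge2$, we obtain a set $Q_i$ of $h$ places such that $q_v\equiv1\bmod\ell^i$, the element $\bar\rho(\mathrm{Fr}_v)$ is conjugate to a strongly regular $\bar t_v\in\hat T(k)$, and
$$H^1(\Gamma_{F,S},\hat{\mathfrak g}_k)\hookrightarrow\bigoplus_{v\in Q_i}H^1(F_v,\hat{\mathfrak g}_k).\tag{5.1}$$

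Let $R_i$ be the deformation ring for $S\cup Q_i$. Let $R_i^\square$ be its version with framings at $S$, which has $|S|\dim\hat G$ more variables. At $v\in Q_i$ all lifts factor through $\hat T$. This gives a map $\mathcal O[\Delta_i]\to R_i$, where $\Delta_i$ is the $\ell$-part of $\prod_{v\in Q_i}T(k_v)$. Let $S_\infty$ have the framing variables and $rh$ further variables mapping onto $\Delta_i$. Then $R_i^\square/\mathfrak a=R$.

By (5.1), the dual Selmer group vanishes. The Greenberg–Wiles formula then shows that the tangent space of $R_i^\square$ relative to $R^{\rm loc}$ has dimension $rh$. So we get a surjection
$$R_\infty=R^{\rm loc}[[x_1,\dots,x_{rh}]]\to R_i^\square ,$$
and $\dim R_\infty=\dim S_\infty$.

This surjection is an isomorphism modulo the $i$-th power of the maximal ideal. Indeed, consider a small extension of quotients of $R_\infty/\mathfrak m^i$. The local deformations at $Q_i$ lift along it, because $q_v\equiv1\bmod\ell^i$. Those at $S$ come with given lifts. By Poitou–Tate duality and (5.1), there is then a global lift inducing the given lifts at $S$.

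Let $K(i)$ be the kernel of $I_{S\cup Q_i}\to\Delta\times\Delta_i$. The double cosets of dominant cocharacters at $v\in Q_i$ act on $M(K(i))$ through the exponents of the Jacquet modules. Let $M_i$ be the direct summand on which these exponents reduce to $\bar t_v$.

By Corollary 3.2.4, $M_i$ is free over $\mathcal O[\Delta\times\Delta_i]$. By (F1), the group $\Delta_i$ acts on it through $R_i$, and (3) holds for it. By (F5), the unramified principal series with parameter lifting $\bar t_v$ is irreducible. It has exactly one exponent lifting $\bar t_v$. So the $\Delta_i$-coinvariants of $M_i[1/\ell]$ are isomorphic to $M(K_1)[1/\ell]$.

Now add the framing variables and pass to the limit along a subsequence. The isomorphism in (2) survives, because a module over the étale algebra $R[\Delta][1/\ell]$ is determined by its traces. ∎

### 5.2.

**Theorem 5.2.1.** *Under the assumptions of this section, the formula of Theorem 1.0.1 holds.*

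*Proof.* By Lemma 2.3.1 and Proposition 5.1.1(1), the ring $R_\infty$ is finite over $S_\infty$. It is unramified at every lift of $\bar\rho$. Since the dimensions agree, it is étale there. Hence each lift is a regular point of a unique component.

Let $\deg B$ be the generic degree of a component $B$ over $S_\infty$. Then $B$ carries exactly $\deg B$ lifts. Define the degree of cycles on the special fibre in the same way, over $S_\infty/\lambda$. Reduction preserves degrees. Put $\delta=\deg\mathsf Z>0$.

*Step 1: the cycle of $M_\infty(1)$.* Each $M_\infty(\chi)$ is free over $S_\infty$. So its cycle is a sum of components of $R_\infty$, and the reduction of this cycle is the cycle of $M_\infty(\chi)/\lambda$. The last module is independent of $\chi$.

Take $\chi$ regular. By Proposition 5.1.1(3) and Lemma 4.3.1, the components that can occur are the $Z(w\chi)$ with $w\in\mathbf W$. Each of them reduces to $\mathsf Z$. So the common reduction is $\mu\mathsf Z$, for an integer $\mu\geq0$.

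The cycle of $M_\infty(1)$ and the cycle $\mu Z(1)$ now have the same reduction. By Lemma 4.3.2 they are equal. In particular
$$\operatorname{rk}M(I_S)=\mu\delta .$$
Let $B$ be the component through $\rho$. At this regular point, the Cohen–Macaulay module $M_\infty(1)$ is locally free. Therefore
$$\dim\mathcal A_\rho(I_S)=\mu\,a_B.\tag{5.2}$$

*Step 2: the value of $\mu$.* We estimate both sides of Corollary 3.3.3. The implied constants depend only on the root datum and on $|S|$.

All but $O(\ell^{r|S|-1})$ elements of $(X_*/\ell)^S$ are regular, and $\mathbf W$ acts freely on the regular ones. For regular $\nu$, the module $M(K_\nu)$ has rank $\mu\delta$. For the other $\nu$ its rank is at most $\mu\delta$, since $K_\nu$ contains a conjugate of $I_S$. Hence
$$\sum_\nu\operatorname{rk}M(K_\nu)=\mu\,\delta\,\ell^{r|S|}\big(|\mathbf W|^{-1}+O(1/\ell)\big).$$

A lift becomes unramified over $E$ exactly when $\gamma^\ell=1$. It then has a type in $\mathbf T[\ell]/W_H$. By Proposition 4.2.1, there are at most $\delta$ lifts of each type. By Lemma 4.3.1, there are exactly $\delta$ of each regular type, and these all satisfy $\gamma^\ell=1$. So the number of lifts in Corollary 3.3.3 is
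$$\delta\,\ell^{r|S|}\big(|W_H|^{-1}+O(1/\ell)\big).$$

Comparing the two estimates gives $\mu=[\mathbf W:W_H]+O(1/\ell)$. As $\mu$ is an integer and $\ell$ is large, $\mu=[\mathbf W:W_H]$. The theorem follows from (5.2) and Lemma 4.2.2. ∎

## 6. Descent to the original constant field

In this section we deduce the main theorem from Theorem 5.2.1, and we end with an example.

### 6.1. Proof of Theorem 1.0.1

We may assume that $|S|\geq2$. Indeed, add to $S$ a place at which Frobenius is strongly regular. By (F1), (F2) and (F5), this multiplies both sides of the formula by $|W|$.

Since $\operatorname{Pic}^0(X)$ is finite, there is then a function $f\in F^\times$ whose divisor has support exactly $S$. Put
$$m=\prod_{x\in S}\mathsf e(\mathcal B^{s_x,N_x}).$$
Let $\alpha_1,\dots,\alpha_c$ be the Frobenius eigenvalues on $H^1(\overline X^\circ,\operatorname{Ad}\rho)$, together with the numbers $q_x$ for $x\in S$. By (F2), none of them equals $1$.

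Choose a prime $n>m$ which splits completely in $\mathbb Q(\alpha_1,\dots,\alpha_c)$. Take it so large that every prime $\ell'\geq n$ has the following properties:

- It is large in our sense, and Lemma 2.2.1 holds for it.
- The numbers $\alpha_i$ and $\alpha_i-1$ are units above $\ell'$.
- It does not divide $q-1$, the degrees of the places of $S$, or the multiplicities in the divisor of $f$.
- It does not divide the number of components of the Zariski closure of any $\langle s_x\rangle$.

Let $\ell$ be a prime factor of $(q^n-1)/(q-1)$. Then $q$ has order $n$ modulo $\ell$, so $\ell>n$. The places of $S$ are inert in $F_{n\ell}$. Replacing $s_x$ by $s_x^{n\ell}$ does not change the Zariski closure of the group it generates, so it does not change $m$.

*The field $F_{n\ell}$.* We apply Theorem 5.2.1 to $\rho_\ell$ over this field, with $E=F_{n\ell}(f^{1/\ell})$. The extension $E/F$ is Galois and metabelian, so $\bar\rho_\ell$ is big over $E$. The Frobenius elements at $S$ are $\ell$-th powers. Unipotent elements of $\hat G(k)$ have order dividing $\ell$, so these powers are semisimple. Thus the dimension over $F_{n\ell}$ is $m$.

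For the two remaining steps, let $\ell'\in\{n,\ell\}$ be the coefficient prime. By bigness, $\hat{\mathfrak g}_k$ has no geometric invariants. Also $\overline X^\circ$ is affine. So $H^1(\overline X^\circ,\hat{\mathfrak g}_k)$ is the reduction of a lattice in $H^1(\overline X^\circ,\operatorname{Ad}\rho_{\ell'})$. It follows that
$$H^1(\Gamma_{F_j,S},\hat{\mathfrak g}_k)=0\quad\text{if }\ \bar\alpha_i^{\,j}\neq1\text{ for all }i.$$

*From $F_{n\ell}$ to $F_\ell$.* Use the coefficient prime $n$. Each $\bar\alpha_i$ lies in $\mathbb F_n^\times\setminus\{1\}$, so its order is prime to $n\ell$. Hence $\bar\alpha_i^{\,\ell}$ and $\bar\alpha_i^{\,n\ell}$ differ from $1$. Since $m<n$, Corollary 3.3.2 shows that the dimension over $F_\ell$ is $m$.

*From $F_\ell$ to $F$.* Use the coefficient prime $\ell$. Now $\bar\alpha_i\neq1$, and therefore $\bar\alpha_i^{\,\ell}\ne1$. Since $m<\ell$, Corollary 3.3.2 shows that the dimension over $F$ is $m$. ∎

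### 6.2. The subregular orbit of $G_2$

Let $G=G_2$, and let $N_x$ be subregular. Its Springer fibre is a tree of four projective lines. The component group $S_3$ permutes the three outer lines.

The factor $\mathsf e(\mathcal B^{s_x,N_x})$ is the trace of $s_x$ on the cohomology of this tree. It equals $5$, $3$ or $2$, according as $s_x$ acts by the identity, a transposition or a $3$-cycle. Suppose that the monodromy is subregular at every place of $S$, and that these three cases occur at $a$, $b$ and $c$ places. Then
$$\dim\mathcal A_\rho(I_S)=5^a\,3^b\,2^c .$$

**Remark 6.2.1.** The conjecture of Kottwitz and Arthur refines the factor $5$ as $3+2\cdot1$. It asks for a three-dimensional Hecke module with multiplicity one and a one-dimensional module with multiplicity two. We have not proved this refinement: Theorem 1.0.1 gives the dimension of $\mathcal A_\rho(I_S)$, but in general not its decomposition under the Iwahori–Hecke algebras. Parameters with smaller image, or with non-unipotent monodromy, are also not covered.

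## References

[AGKRRV] D. Arinkin, D. Gaitsgory, D. Kazhdan, S. Raskin, N. Rozenblyum, Y. Varshavsky, *The stack of local systems with restricted variation and geometric Langlands theory with nilpotent singular support*, arXiv:2010.01906.

[Ar] J. Arthur, *Unipotent automorphic representations: conjectures*, Astérisque 171–172 (1989).

[BCHN] D. Ben-Zvi, H. Chen, D. Helm, D. Nadler, *Coherent Springer theory and the categorical Deligne–Langlands correspondence*, Invent. Math. 235 (2024).

[BFHKT] G. Böckle, T. Feng, M. Harris, C. Khare, J. Thorne, *Cyclic base change of cuspidal automorphic representations over function fields*, arXiv:2205.04499.

[BGP] G. Böckle, W. Gajda, S. Petersen, *On the semisimplicity of reductions and adelic openness for $E$-rational compatible systems over global function fields*, arXiv:1901.03654.

[BHKT] G. Böckle, M. Harris, C. Khare, J. Thorne, *$\hat G$-local systems on smooth projective curves are potentially automorphic*, Acta Math. 223 (2019).

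[De1] P. Deligne, *Les constantes des équations fonctionnelles des fonctions $L$*, Lecture Notes in Math. 349 (1973).

[De2] P. Deligne, *La conjecture de Weil II*, Publ. Math. IHÉS 52 (1980).

[DHKM] J.-F. Dat, D. Helm, R. Kurinczuk, G. Moss, *Moduli of Langlands parameters*, arXiv:2009.06708.

[DN] S. Dhar, S. Nadimpalli, *Jacquet modules of Tate cohomology and base change lifting*, arXiv:2507.09773.

[Dr] V. Drinfeld, *On the pro-semisimple completion of the fundamental group of a smooth variety over a finite field*, Adv. Math. 327 (2018).

[EG] M. Emerton, T. Gee, *A geometric perspective on the Breuil–Mézard conjecture*, J. Inst. Math. Jussieu 13 (2014).

[Fu] W. Fulton, *Intersection theory*, second edition, Springer, 1998.

[Ga] D. Gaitsgory, *On de Jong's conjecture*, Israel J. Math. 157 (2007).

[GL] A. Genestier, V. Lafforgue, *Chtoucas restreints pour les groupes réductifs et paramétrisation de Langlands locale*, arXiv:1709.00978.

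[GR] D. Gaitsgory, S. Raskin, *Geometric Langlands in positive characteristic from characteristic zero*, arXiv:2508.02237.

[Gu] R. Guralnick, *Small representations are completely reducible*, J. Algebra 220 (1999).

[Ka] S. Kato, *Irreducibility of principal series representations for Hecke algebras of affine type*, J. Fac. Sci. Univ. Tokyo 28 (1981).

[KL] D. Kazhdan, G. Lusztig, *Proof of the Deligne–Langlands conjecture for Hecke algebras*, Invent. Math. 87 (1987).

[Ko] R. Kottwitz, *Stable trace formula: cuspidal tempered terms*, Duke Math. J. 51 (1984).

[Laf1] L. Lafforgue, *Chtoucas de Drinfeld et correspondance de Langlands*, Invent. Math. 147 (2002).

[Laf2] V. Lafforgue, *Chtoucas pour les groupes réductifs et paramétrisation de Langlands globale*, J. Amer. Math. Soc. 31 (2018).

[LV] E. Lindenstrauss, A. Venkatesh, *Existence and Weyl's law for spherical cusp forms*, Geom. Funct. Anal. 17 (2007).

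[O1] OpenAI, *The restricted geometric Langlands equivalence in positive characteristic*, preprint, github.com/openai/math, 2026.

[O2] OpenAI, *Constructible tame Hecke eigensheaves in positive characteristic*, preprint, ibid., 2026.

[O3] OpenAI, *Tame Hecke eigensheaves with several marked points*, preprint, ibid., 2026.

[Se1] J.-P. Serre, *Local fields*, Springer, 1979.

[Se2] J.-P. Serre, *Complète réductibilité*, Séminaire Bourbaki, exposé 932.

[Sh] J. Shotton, *The Breuil–Mézard conjecture when $l\neq p$*, Duke Math. J. 167 (2018).

[Ta] R. Taylor, *Automorphy for some $l$-adic lifts of automorphic mod $l$ Galois representations II*, Publ. Math. IHÉS 108 (2008).

[TV] D. Treumann, A. Venkatesh, *Functoriality, Smith theory, and the Brauer homomorphism*, Ann. of Math. 183 (2016).
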